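\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
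\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}

\begin{document}

\title[Multiplicities of limits of discrete series]{Coherent cohomology and multiplicities of limits of discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study automorphic vector bundles on compact Shimura varieties of Hodge type, at fixed level and growing weight. In every degree and every Weyl chamber, walls included, we show that the dimension of the cohomology equals its $L^2$ prediction, with an error which saves a full power of the weight. As an application, we obtain the same saving for the multiplicities of all non-degenerate limits of discrete series, holomorphic or not. The main ingredient is a finiteness theorem: the cohomology of these bundles is interpolated by complexes whose cohomology is finitely generated over a $p$-adically completed enveloping algebra.
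\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected linear semisimple Lie group and $\Gamma\subset G$ a cocompact arithmetic lattice. For an irreducible unitary representation $\pi$, write $m(\pi,\Gamma)$ for its multiplicity in $L^2(\Gamma\backslash G)$. If $\pi$ is a sufficiently regular discrete series, this multiplicity is given by a formula. If $\pi$ is tempered but not square-integrable, the trace formula cannot separate $\pi$ from the nearby spectrum, and it improves only slightly on the trivial bound given by the Plancherel density. A basic problem is to improve the trivial bound by a power as $\pi$ varies with $\Gamma$ fixed.

Two classes of such representations occur in the cohomology of locally symmetric spaces. Those of the first class occur in Betti cohomology, and they exist only when $G$ has no discrete series. The second class consists of the non-degenerate limits of discrete series on Hermitian groups. They have singular infinitesimal character, and they occur in coherent cohomology but not in Betti cohomology. This paper solves the problem for the second class, for compact Shimura varieties of Hodge type.

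\subsection{Previous work}

In the level aspect, the qualitative theory is due to DeGeorge--Wallach \cite{DW}. Duke \cite{Du} saved a power for classical forms of weight one. Calegari--Emerton \cite{CE} saved a power in $p$-adic towers for representations of the first class, using the finite generation of completed homology over an Iwasawa algebra.

In the weight aspect, the model case is that of Bianchi forms of weight $k$, where the trivial bound is $k^2$. Finis--Grunewald--Tirao \cite{FGT} obtained $k^2/\log k$ from the trace formula. Marshall \cite{Ma1} and Hu \cite{Hu} obtained $k^{5/3+\epsilon}$ and $k^{3/2+\epsilon}$. Fu \cite{Fu} proved the sharp bound $O(k)$ by passing to the completed enveloping algebras of Ardakov--Wadsley \cite{AW}. More generally, for $\mathrm{SL}_2$ over a number field which is not totally real, he saved a factor equal to the smallest weight. See \cite{Ma2} for $\mathrm{GL}_3$, and \cite{GS} for a conjecture covering general groups.

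These results in the weight aspect all start from a finite complex which computes the cohomology of every local system at once. A triangulation provides such a complex for Betti cohomology. It provides nothing for a vector bundle of singular weight, so the methods above do not reach limits of discrete series.

\subsection{Main results}\label{sec:results}

Let $(\bG,\mathcal X)$ be a Shimura datum of Hodge type such that $\bG^{\mathrm{ad}}$ is $\Q$-simple and $\Q$-anisotropic. Let $G$ be the identity component of $\bG^{\mathrm{der}}(\R)$. Compact factors are allowed. Let $K\subset G$ be the stabilizer of a point of $\mathcal X$, and write $\fg_\C=\fk_\C\oplus\fp^+\oplus\fp^-$, where $\fp^+$ is the holomorphic tangent space. Fix a Cartan subalgebra $\ft\subset\fk$ and a positive system $\Phi^+$ containing the roots of $\fp^+$, with half sum $\rho$.

Let $\Gamma\subset G\cap\bG^{\mathrm{der}}(\Q)$ be a torsion-free arithmetic subgroup, and put $X=\Gamma\backslash G/K$. The irreducible representation $\tau_\nu$ of $K$ of highest weight $\nu$ defines a holomorphic vector bundle $W_\nu$ on the projective manifold $X$. We always write $\Lambda=\nu+\rho$. For $b\ge0$, set
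\[
D(\Lambda)=\prod_{\alpha\in\Phi^+}\bigl(1+|\langle\Lambda,\alpha^\vee\rangle|\bigr),\qquad
g_b(\Lambda)=\min\bigl\{|\langle\Lambda,\alpha^\vee\rangle| : |\langle\Lambda,\alpha^\vee\rangle|>b\bigr\},
\]
with $g_b(\Lambda)=1$ if the last set is empty. The quantity $D(\Lambda)$ is the trivial bound.

If $\Lambda$ is regular, let $d(\Lambda)$ be the formal degree of the discrete series with parameter $\Lambda$, and let $q(\Lambda)$ be the number of roots $\alpha$ of $\fp^+$ with $\langle\Lambda,\alpha^\vee\rangle>0$. If $\Lambda$ is singular, we agree that $i\ne q(\Lambda)$ for every $i$.

\begin{thm}\label{thm:main}
Fix $b\ge0$. For all $\nu$ and all $i$,
\[
h^i(X,W_\nu)=
\begin{cases}
\vol(\Gamma\backslash G)\,d(\Lambda)+O_{\Gamma,b}\bigl(D(\Lambda)/g_b(\Lambda)\bigr)&\text{if } i=q(\Lambda),\\[2pt]
O_{\Gamma,b}\bigl(D(\Lambda)/g_b(\Lambda)\bigr)&\text{if } i\ne q(\Lambda).
\end{cases}
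\]
\end{thm}

Recall that a limit of discrete series has a singular parameter $\Lambda$. It is \emph{non-degenerate} if $\Lambda$ is orthogonal to no compact root.

\begin{cor}\label{cor:limits}
Fix $b\ge0$. If $\pi$ is a non-degenerate limit of discrete series of $G$ with parameter $\Lambda$, then
\[
m(\pi,\Gamma)\ll_{\Gamma,b}D(\Lambda)/g_b(\Lambda).
\]
In particular, let $\pi_j$ be such limits with parameters $\Lambda_0+j\Lambda_1$, where $\Lambda_1\neq0$. Let $N$ be the number of positive roots not orthogonal to $\Lambda_1$, so that the trivial bound is $j^N$. Then $m(\pi_j,\Gamma)\ll j^{N-1}$.
\end{cor}

\begin{rem}
1) In the following examples the weight at the compact factors is fixed. For $\mathrm{SU}(2,1)$, the bound $j^2$ becomes $j$. For $\mathrm{Sp}_4(\R)$ and the two generic limits with parameter $(j,-j)$, the bound $j^3$ becomes $j^2$. For $\mathrm{SU}(2,2)$ and the parameter $(j,-j;j,-j)$, the bound $j^4$ becomes $j^3$.

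2) The saving has the same shape as in Fu's theorem. The implied constants are ineffective, and we prove no lower bounds. Degenerate limits and non-compact quotients are not treated.
\end{rem}

The proof has a $p$-adic part and an archimedean part. The $p$-adic part (Theorem \ref{thm:rigid}) is a statement about any proper formal scheme with a torus torsor which is, modulo $p^2$, pulled back from a flag variety. It says that, along suitable subsequences of weights, each cohomology group has dimension equal to an integer multiple of a Weyl dimension, up to an error of the required size. The Hodge--Tate period map shows that this applies to Shimura varieties. The archimedean part (Proposition \ref{prop:little-o}) gives the qualitative bound $o(D(\Lambda))$ for $i\ne q(\Lambda)$. This forces the integer to vanish.

Several ideas come from earlier work. Counting multiplicities by reducing a module over a completed enveloping algebra modulo $p$ is due to Fu \cite{Fu}. Our interpolating module is an integral, finite-level counterpart of the sheaf of locally analytic functions studied by Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}, from whom we take the roles of the nilpotent radical and of the horizontal Cartan action. Approximating the period map on formal models goes back to Scholze \cite{Sc} and Pilloni--Stroh \cite{PS}. Cutkosky--Srinivas \cite{CuS} had earlier used $p$-adic interpolation to study the cohomology of powers of a line bundle.

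Section \ref{sec:alg} estimates ranks of matrices over completed enveloping algebras. Section \ref{sec:fin} proves the finiteness theorem and deduces Theorem \ref{thm:rigid}. Section \ref{sec:HT} verifies its hypothesis for Shimura varieties. Section \ref{sec:arch} contains the archimedean estimate, and Section \ref{sec:proof} combines the two parts.

\subsection{Notations}

We fix an odd prime $p$ and an isomorphism $\overline\Q_p\cong\C$. The letter $E$ denotes a finite extension of $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $k$. The word \emph{complete} means $p$-adically complete and separated. We write $h^i$ for $\dim H^i$. The notation $f\ll g$ means $f=O(g)$, and $f\asymp g$ means $f\ll g\ll f$.

\section{Completed enveloping algebras}\label{sec:alg}

In this section, we show that the rank of a fixed matrix over a completed enveloping algebra is close to an integer multiple of the dimension of the representation on which it acts.

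Let $H$ be a split connected reductive group over $\cO$, with Borel subgroup $B=TN$. Write $\fh$ and $\fn$ for the Lie algebras of $H$ and $N$. In Sections \ref{sec:alg} and \ref{sec:fin}, the positive roots are those which do \emph{not} occur in $B$. For a dominant weight $\lambda$, let $V_\lambda$ be the irreducible representation of $H_E$ of highest weight $\lambda$.

For each simple root $\alpha$, fix a positive multiple $\omega_\alpha$ of the corresponding fundamental weight which lies in the root lattice. For a non-empty set $I$ of simple roots, let $\mathcal P_I$ be the set of weights $\lambda=\sum_{\alpha\in I}\lambda_\alpha\omega_\alpha$ with integers $\lambda_\alpha\ge1$. Put
\[
m(\lambda)=\min_{\alpha\in I}\lambda_\alpha,\qquad e(\lambda)=\dim V_\lambda/m(\lambda).
\]
Let $\Phi_I$ be the set of positive roots whose support meets $I$. Weyl's dimension formula gives
\begin{equation}\label{eq:weyl}
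\dim V_\lambda\asymp\prod_{\beta\in\Phi_I}\langle\lambda,\beta^\vee\rangle\qquad(\lambda\in\mathcal P_I).
\end{equation}

\subsection{Preliminaries}

Let $R$ be a complete flat $\cO$-algebra, topologically of finite type. Let $U_R^\circ$ be the $p$-adic completion of the enveloping algebra of the Lie $R$-algebra $p\fh_R$, and put $U_R=U_R^\circ[1/p]$. We omit the subscript when $R=\cO$. By the Poincar\'e--Birkhoff--Witt theorem, $U_R^\circ$ is torsion-free and
\[
U_R^\circ/\varpi\cong(R/\varpi)\otimes_k\Sym(\fh_k).
\]
Hence $U_R^\circ$ is left and right Noetherian. Every algebraic representation of $H_E$ is a $U$-module.

If $u\in H(R)$ and $u\equiv1\bmod p^2$, then $\log u\in p^2\fh_R\subset pU_R^\circ$. Since $p$ is odd, we can define
\[
[u]=\exp(\log u)\in1+pU_R^\circ .
\]
The Campbell--Hausdorff formula gives $[uu']=[u][u']$. Conjugation by $[u]$ induces $\Ad(u)$ on $p\fh_R$, and $[u]$ acts as $u$ on every algebraic representation.

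We will use the following consequence of successive approximation: if a complex of complete torsion-free $\cO$-modules is exact modulo $\varpi$ in some degree, then it is exact in that degree.

\begin{lem}\label{lem:tor}
For an algebraic representation $V$ of $H_E$, we have $U_R\otimes^{\mathbf L}_UV=R\otimes_\cO V$.
\end{lem}

\begin{proof}
Choose an $H$-stable lattice $V^\circ\subset V$ and a resolution $P_\bullet\to V^\circ$ by finite free $U^\circ$-modules. All terms are torsion-free, so the resolution stays exact modulo $\varpi$, and then after tensoring with $R/\varpi$ over $k$. Thus $U_R^\circ\otimes_{U^\circ}P_\bullet\to R\otimes_\cO V^\circ$ is exact modulo $\varpi$, and hence exact. Now invert $p$.
\end{proof}

\subsection{Polynomial solutions of differential operators}

Let $x=(x_1,\dots,x_n)$. Let $\cW^\circ$ be the $p$-adic completion of the ring of differential operators generated over $\cO$ by the $x_j$ and the $p\partial_j$, and put $\cW=\cW^\circ[1/p]$. An element of $\cW$ is uniquely a sum $\sum c_{a,b}x^a(p\partial)^b$ over multi-indices, with $c_{a,b}\to0$. It acts on the Tate algebra $E\langle x\rangle$. The ring $\cW^\circ/\varpi$ is a polynomial ring $k[x,\xi]$, where $\xi_j$ is the class of $p\partial_j$.

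\begin{lem}\label{lem:kernel}
Let $f\in\cW^\circ$ have non-zero reduction $\bar f$, of degree at most $\delta$ in $\xi$. Then the space of polynomials $\phi\in E[x]$ with $f\phi=0$ and $\deg_{x_j}\phi<d_j$ for all $j$ has dimension at most
\[
\delta\cdot d_1\cdots d_n/\min_jd_j .
\]
\end{lem}

\begin{proof}
Let $\phi_1,\dots,\phi_r\in\cO[x]$ be a basis of this space. Let $\cO'$ be the completion of $\cO[x]_{(\varpi)}$. It is a discrete valuation ring which contains $\cO\langle x\rangle$ and has residue field $k(x)$. Let $L\subset(\cO')^r$ be the $\cO'$-span of the vectors
\[
v_b=\bigl((p\partial)^b\phi_1,\dots,(p\partial)^b\phi_r\bigr).
\]
Note that $v_b=0$ if $b_j\ge d_j$ for some $j$.

The module $L$ has rank $r$. Otherwise there are $c_i\in E[x]$, not all zero, with $\sum_ic_i\partial^b\phi_i=0$ for every $b$. Choose a point $x_0$ at which some $c_i$ is non-zero. Then $\sum_ic_i(x_0)\phi_i$ has zero Taylor series at $x_0$, contradicting linear independence.

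Consider the $k(x)$-linear surjection $k(x)[\xi]\to L/\varpi L$ sending $\xi^b$ to $v_b$. For a multi-index $c$, write $(p\partial)^cf=\sum_bf_{c,b}(p\partial)^b$ with $f_{c,b}\in\cO\langle x\rangle$. This operator kills every $\phi_i$, so $\sum_bf_{c,b}v_b=0$. Its reduction is $\xi^c\bar f$. Therefore the surjection factors through
\[
k(x)[\xi]/(\bar f,\xi_1^{d_1},\dots,\xi_n^{d_n}).
\]
Let $\xi^a$ be the leading monomial of $\bar f$ for a monomial order. The quotient is spanned by the monomials $\xi^b$ with all $b_j<d_j$ which are not divisible by $\xi^a$. There are at most $\sum_ja_j\prod_{l\ne j}d_l$ of them, and $\sum_ja_j\le\delta$.
\end{proof}

The next lemma makes $\delta$ uniform in analytic families. It is a form of a finiteness lemma of Denef--van den Dries \cite{DD}.

\begin{lem}\label{lem:uniform}
Let $y=(y_1,\dots,y_s)$, and let $f_y=\sum c_{a,b}(y)x^a(p\partial)^b$ with $c_{a,b}\to0$ in $E\langle y\rangle$. There is an integer $\delta$ with the following property. If $\lambda\in\cO^s$ and $f_\lambda\ne0$, then a scalar multiple of $f_\lambda$ lies in $\cW^\circ$ and has non-zero reduction of degree at most $\delta$ in $\xi$.
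\end{lem}

\begin{proof}
The ideal generated by the $c_{a,b}$ is closed, and it is generated by finitely many of them, say $c_1,\dots,c_r$. By the open mapping theorem, $c_{a,b}=\sum_ju_{a,b,j}c_j$ with $\|u_{a,b,j}\|\ll\|c_{a,b}\|$. Hence $\|u_{a,b,j}\|<1$ for all $(a,b)$ outside a finite set $\Sigma$. If $f_\lambda\ne0$ and $(a,b)\notin\Sigma$, it follows that $|c_{a,b}(\lambda)|<\max_j|c_j(\lambda)|$. After dividing $f_\lambda$ by a coefficient of maximal absolute value, only indices in $\Sigma$ survive modulo $\varpi$.
\end{proof}

\subsection{Ranks of matrices}

Fix $I$, and let $\cA=U[y_\alpha:\alpha\in I]$ be a polynomial ring in central variables. It is Noetherian. For $\lambda\in\mathcal P_I$, we make $V_\lambda$ an $\cA$-module by letting $y_\alpha$ act as $\lambda_\alpha$. A matrix $Q$ over $\cA$ of size $r_1\times r_2$ then gives a linear map $Q_\lambda:V_\lambda^{r_2}\to V_\lambda^{r_1}$.

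\begin{prop}\label{prop:rank}
Every sequence in $\mathcal P_I$ with $m(\lambda)\to\infty$ has a subsequence with the following property. For each matrix $Q$ over $\cA$, there is an integer $r$ such that, along the subsequence,
\[
\rank Q_\lambda=r\dim V_\lambda+O_Q\bigl(e(\lambda)\bigr).
\]
\end{prop}

\begin{proof}
\textit{Step 1. Coordinates.} After passing to a subsequence, we can write $I=\{\alpha_1,\dots,\alpha_s\}$ so that $\lambda_{\alpha_1}\ge\dots\ge\lambda_{\alpha_s}$ for every term. The \emph{level} of $\beta\in\Phi_I$ is the least $t$ such that $\alpha_t$ lies in the support of $\beta$. Multiply the root subgroups for $\beta\in\Phi_I$ in order of increasing level. This gives coordinates $x=(x_\beta)$, defined over $\cO$, on the big cell of the partial flag variety attached to $I$.

By the Borel--Weil theorem, $V_\lambda=\Ind_B^H\lambda$ is a space of functions on $H_E$. It embeds in $E[x]$ by restriction. It is spanned by products with $\lambda_\alpha$ factors from $V_{\omega_\alpha}$ for each $\alpha\in I$. The functions in $V_{\omega_{\alpha_t}}$ are right invariant under the root subgroups whose roots do not involve $\alpha_t$. They therefore depend only on the coordinates of level at most $t$. So if $\beta$ has level $t$, the degree in $x_\beta$ of an element of $V_\lambda$ is $O(\lambda_{\alpha_t})$. In particular, there is an integer $C\ge1$ with
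\begin{equation}\label{eq:deg}
\deg_{x_\beta}\phi<C\langle\lambda,\beta^\vee\rangle\qquad(\phi\in V_\lambda,\ \beta\in\Phi_I).
\end{equation}

An element of $\fh$ acts on $V_\lambda$ as the sum of a vector field with coefficients in $\cO[x]$ and a function $\sum_\alpha\lambda_\alpha a_\alpha(x)$ with $a_\alpha\in\cO[x]$. Neither the vector field nor the $a_\alpha$ depends on $\lambda$. Replacing $\lambda_\alpha$ by $y_\alpha$ and completing, we attach to each $f\in\cA$ a family $f_y$ as in Lemma \ref{lem:uniform}. The map $f\mapsto f_\lambda$ is a ring homomorphism $\cA\to\cW$, and $f$ acts on $V_\lambda\subset E\langle x\rangle$ as $f_\lambda$.

\textit{Step 2. Single elements.} Since $E\langle y\rangle$ is Noetherian, we may choose an infinite subsequence whose vanishing ideal is maximal among the vanishing ideals of infinite subsequences. Every element of $E\langle y\rangle$ then vanishes either at all terms or at only finitely many.

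Let $J\subset\cA$ be the two-sided ideal of those $f$ with $f_\lambda=0$ for all terms $\lambda$. If $f\notin J$, then $f_\lambda\ne0$ for all but finitely many terms. We have $\langle\lambda,\beta^\vee\rangle\ge m(\lambda)$ for $\beta\in\Phi_I$. So Lemmas \ref{lem:kernel} and \ref{lem:uniform}, together with \eqref{eq:weyl} and \eqref{eq:deg}, give
\begin{equation}\label{eq:corank}
\dim\ker(f\mid V_\lambda)=O_f\bigl(e(\lambda)\bigr)\qquad(f\notin J).
\end{equation}
Since $e(\lambda)=o(\dim V_\lambda)$, a product of two elements outside $J$ acts non-trivially on some $V_\lambda$. Hence $\cA/J$ is a Noetherian domain, and it satisfies both Ore conditions.

\textit{Step 3. Matrices.} We argue by elimination, as is usual in approximation theorems for ranks (compare \cite{GS}). By the Ore conditions, the image of $Q$ over $\cA/J$ can be made diagonal by finitely many operations of three kinds: permuting rows or columns, adding a multiple of one row or column to another, and multiplying a row or column by a non-zero element. Rows are multiplied on the left and columns on the right. The first two kinds do not change $\rank Q_\lambda$. By \eqref{eq:corank}, the third changes it by $O(e(\lambda))$. Take $r$ to be the number of non-zero diagonal entries, and apply \eqref{eq:corank} once more.
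\end{proof}

\section{A finiteness theorem}\label{sec:fin}

In this section, we construct a complex of $U^\circ$-modules which interpolates the cohomology of a family of line bundles, and we prove that its cohomology is finitely generated.

\subsection{The interpolating complex}

Let $\fY$ be a proper flat formal $\cO$-scheme, with rigid generic fibre $Y$.

\begin{defn}
A \emph{period atlas} on $\fY$ consists of a finite affine cover $\fY=\bigcup_a\Spf R_a$, with intersections $\Spf R_{ab}$, and of elements $g_a\in H(R_a)$ and $b_{ab}\in B(R_{ab})$, such that:
\begin{enumerate}
\item the images $t_{ab}\in T(R_{ab})$ of the $b_{ab}$ form a cocycle;
\item the elements $u_{ab}=g_ab_{ab}g_b^{-1}$ are congruent to $1$ modulo $p^2$.
\end{enumerate}
For a character $\mu$ of $T$, we write $\cL_\mu$ for the line bundle with transition functions $\mu(t_{ab})$.
\end{defn}

Modulo $p^2$, the $g_a$ define a morphism to $H/B$, and the $\cL_\mu$ are pulled back along it. This morphism need not lift to $\fY$.

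Fix a period atlas. Also fix $z\in\operatorname{Lie}T$ such that $\langle\mu,z\rangle\ne0$ for every non-zero character $\mu$. It suffices to take coordinates in $\Z_p$ which are linearly independent over $\Q$.

For an affine open $\Spf R\subset\Spf R_a$, put
\[
\fn_a=p\Ad(g_a)\fn_R,\qquad z_a=p\Ad(g_a)z,\qquad \cM_a(R)=U_R^\circ/\fn_aU_R^\circ .
\]
Then $\cM_a(R)$ is a complete right $U_R^\circ$-module. Since $z_a$ normalizes $\fn_a$, left multiplication by $z_a$ is an endomorphism of it.

\begin{lem}\label{lem:glue}
On affine opens of $\Spf R_{ab}$, left multiplication by $[u_{ab}]$ induces isomorphisms $\cM_b(R)\to\cM_a(R)$. They satisfy the cocycle condition and carry $z_b$ to $z_a$.
\end{lem}

\begin{proof}
The group $B$ normalizes $\fn$ and fixes $z$ modulo $\fn$. Hence $\Ad(u_{ab})\fn_b=\fn_a$ and $\Ad(u_{ab})z_b\equiv z_a\bmod\fn_a$. This gives the isomorphisms and the last assertion. On a triple intersection,
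\[
u_{ab}u_{bc}u_{ac}^{-1}=g_a\,(b_{ab}b_{bc}b_{ac}^{-1})\,g_a^{-1}.
\]
The element in parentheses lies in $N(R)$ by (1), and it is congruent to $1$ modulo $p^2$ by (2). So the logarithm of the left side lies in $p\fn_a$. Therefore $[u_{ab}][u_{bc}][u_{ac}]^{-1}\in1+\fn_aU_R^\circ$, and left multiplication by this element is the identity on $\cM_a(R)$.
\end{proof}

We identify the modules $\cM_a(R)$ by these isomorphisms and call the result $\cM(R)$. It carries an endomorphism $Z$, given in the chart $a$ by $z_a$.

\begin{lem}\label{lem:koszul}
The Chevalley--Eilenberg complex $\bigwedge^\bullet\fn_a\otimes_RU_R^\circ$ is a resolution of $\cM_a(R)$, and $\cM_a(R)$ is torsion-free.
\end{lem}

\begin{proof}
Modulo $\varpi$, this is the Koszul complex of a direct summand of the linear forms in the polynomial ring $(R/\varpi)\otimes\Sym(\fh_k)$. It is exact in positive degrees, so the same holds before reduction. The $\varpi$-torsion of $\cM_a(R)$ is a quotient of the first homology of the reduction, which is zero.
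\end{proof}

For a character $\mu$ of $T$, let $C^\bullet_\mu$ be the alternating \v Cech complex of $R\mapsto\cM(R)\otimes_R\cL_\mu(R)$ for our cover. It is a bounded complex of complete torsion-free right $U^\circ$-modules, with an endomorphism $Z$.

\begin{prop}\label{prop:finite}
Each $H^j(C^\bullet_\mu)$ is a finitely generated $U^\circ$-module.
\end{prop}

\begin{proof}
The subbundles $\Ad(g_a)\fn\subset\cO_{\fY_k}\otimes\fh_k$ agree on overlaps. Let $S\subset\fY_k\times\fh_k^*$ be the closed subscheme which they cut out. Since $[u_{ab}]\equiv1\bmod\varpi$, the complex $C^\bullet_\mu/\varpi$ is a \v Cech complex for the pullback of $\cL_\mu$ to $S$. The projection $S\to\fh_k^*$ is proper. Hence $H^j(C_\mu^\bullet/\varpi)$ is finitely generated over $\Sym(\fh_k)=U^\circ/\varpi$, and so is its submodule $H^j(C^\bullet_\mu)/\varpi$.

Choose cocycles $c_1,\dots,c_r$ which generate this submodule. Any cocycle has the form $\sum_ic_if_i+dc'+\varpi c''$ with $f_i\in U^\circ$. By torsion-freeness, $c''$ is again a cocycle. Iterating and using completeness, we see that the $c_i$ generate $H^j(C^\bullet_\mu)$.
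\end{proof}

\subsection{Specialization}

Write $w\cdot\lambda$ for the dot action of the Weyl group, and $\ell(w)$ for the length. Kostant's theorem \cite{Ko} says that, as a representation of $T$,
\[
H_q(\fn,V_\lambda)=\bigoplus_{\ell(w)=q}E(w\cdot\lambda).
\]

\begin{prop}\label{prop:special}
Let $\lambda$ be dominant. Then
\[
H^n\bigl(C^\bullet_\mu[1/p]\otimes_U^{\mathbf L}V_\lambda\bigr)\cong\bigoplus_wH^{n+\ell(w)}(Y,\cL_{w\cdot\lambda+\mu}).
\]
The operator $Z/p$ acts on the summand indexed by $w$ as the scalar $\langle w\cdot\lambda,z\rangle$, and these scalars are pairwise distinct.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:tor} and \ref{lem:koszul},
\[
\Tor_q^U\bigl(\cM_a(R)[1/p],V_\lambda\bigr)=H_q(\fn_a,R\otimes V_\lambda)\cong R\otimes H_q(\fn,V_\lambda),
\]
where the second map is induced by $g_a^{-1}$.

The transition map of Lemma \ref{lem:glue} lifts to the resolutions as $\bigwedge^\bullet\Ad(u_{ab})\otimes[u_{ab}]$. Under the identification above, it therefore acts as $g_a^{-1}u_{ab}g_b=b_{ab}$. The group $N$ acts trivially on $\fn$-homology, so this is the action of $t_{ab}$. In the same way $Z$ lifts to the natural action of $z_a$ on the resolution, and it acts on homology as $pz$.

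Now consider the spectral sequence with $E_1^{j,-q}=\Tor_q^U(C^j_\mu[1/p],V_\lambda)$. We have shown that its row $-q$ is the \v Cech complex of $\bigoplus_{\ell(w)=q}\cL_{w\cdot\lambda+\mu}$ for an affinoid cover of $Y$. Thus
\[
E_2^{j,-q}=\bigoplus_{\ell(w)=q}H^j(Y,\cL_{w\cdot\lambda+\mu}),
\]
and $Z/p$ acts by the stated scalars. They are distinct by the choice of $z$, because the weights $w\cdot\lambda$ are distinct. The differentials commute with $Z$, so they vanish from $E_2$ on. The eigenspaces of $Z$ split the filtration on the abutment.
\end{proof}

\subsection{Dimensions of cohomology groups}

\begin{thm}\label{thm:rigid}
Let $\fY$ be a proper flat formal $\cO$-scheme with a period atlas. Fix $I$, an element $w$ of the Weyl group and a character $\nu_0$ of $T$. Every sequence in $\mathcal P_I$ with $m(\lambda)\to\infty$ has a subsequence along which
\[
h^i(Y,\cL_{w\lambda+\nu_0})=r_i\dim V_\lambda+O\bigl(e(\lambda)\bigr)\qquad\text{for all }i,
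\]
with integers $r_i$ independent of $\lambda$.
\end{thm}

\begin{proof}
Put $\mu=\nu_0-w\cdot0$, so that $w\cdot\lambda+\mu=w\lambda+\nu_0$. Let $\kappa\in E[y]$ be the affine linear polynomial with $\kappa(\lambda)=\langle w\cdot\lambda,z\rangle$. Let $\mathcal C$ be the cone of the endomorphism $Z/p-\kappa$ of $C_\mu^\bullet[1/p]\otimes_U\cA$.

By Proposition \ref{prop:finite}, the bounded complex $\mathcal C$ has finitely generated cohomology over the Noetherian ring $\cA$. It is therefore quasi-isomorphic to a bounded above complex of finite free right $\cA$-modules. Apply Proposition \ref{prop:rank} to the differentials of that complex. Along a subsequence, each $\dim H^n(\mathcal C\otimes^{\mathbf L}_\cA V_\lambda)$ is a fixed integer multiple of $\dim V_\lambda$, up to $O(e(\lambda))$.

On the other hand, $\mathcal C\otimes_\cA^{\mathbf L}V_\lambda$ is the cone of $Z/p-\langle w\cdot\lambda,z\rangle$ on $C^\bullet_\mu[1/p]\otimes^{\mathbf L}_UV_\lambda$. Proposition \ref{prop:special} gives
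\[
\dim H^n(\mathcal C\otimes^{\mathbf L}_\cA V_\lambda)=h^{n+\ell(w)}(Y,\cL_{w\lambda+\nu_0})+h^{n+1+\ell(w)}(Y,\cL_{w\lambda+\nu_0}).
\]
The theorem follows by induction on $i$, starting from $h^{-1}=0$.
\end{proof}

\section{The Hodge--Tate period map modulo $p^2$}\label{sec:HT}

In this section, we construct a period atlas on the flag bundle of a Shimura variety of sufficiently deep level. We return to the notation of Section \ref{sec:results}.

\subsection{Results at infinite level}

Let $M\subset\bG_\C$ be the centralizer of the Hodge cocharacter. Let $P=MN_P$ be the parabolic subgroup opposite to the stabilizer of the Hodge filtration. Let $T\subset M$ be the maximal torus whose Lie algebra contains $\ft$. Let $B_M\supset T$ be the Borel subgroup of $M$ given by the negative compact roots, and put $B=B_MN_P$. For $E$ large enough, these groups are defined and split over $E$. They extend to subgroups of a split model $H$ of $\bG_E$ over $\cO$.

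Fix a sufficiently small tame level. For a compact open $\mathcal K\subset\bG(\Q_p)$, let $\mathcal S_{\mathcal K}$ be the adic space of the Shimura variety over $E$. It is proper. The automorphic vector bundles attached to representations of $M$ come from an $M$-torsor $\mathcal T$ on $\mathcal S_{\mathcal K}$.

\begin{thm}[Scholze, Caraiani--Scholze]\label{thm:CS}
There are a perfectoid space $\mathcal S_\infty\sim\varprojlim_{\mathcal K}\mathcal S_{\mathcal K}$ and a morphism $\pi_{\mathrm{HT}}:\mathcal S_\infty\to(H/P)^{\mathrm{ad}}_E$. The pullback of $\mathcal T$ to $\mathcal S_\infty$ is isomorphic to the pullback along $\pi_{\mathrm{HT}}$ of the $M$-torsor $H/N_P\to H/P$.
\end{thm}

\begin{proof}
See \cite[Theorem IV.1.1]{Sc} and \cite[Theorems 2.1.2 and 2.1.3]{CS}. The last assertion is stated there as an isomorphism of tensor functors on representations of $M$.
\end{proof}

We use two consequences of the relation $\sim$. First, $\mathcal S_\infty$ is quasi-compact and surjects onto each $\mathcal S_{\mathcal K}$. Second, it has a basis of affinoid opens $\cV_\infty$ which are preimages of affinoids $\cV_{\mathcal K}$ at finite level, and for which $\cO^+(\cV_\infty)$ is the completion of $\varinjlim_{\mathcal K}\cO^+(\cV_{\mathcal K})$.

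We also use Elkik's approximation theorem in the form \cite[Proposition 5.4.21]{GR}. Let $A$ be a $p$-torsion-free ring which is henselian along $p$, with completion $\widehat A$, and let $\mathcal Z$ be a smooth affine $A[1/p]$-scheme. Then $\mathcal Z(A[1/p])$ is dense in $\mathcal Z(\widehat A[1/p])$. This applies to $A=\varinjlim\cO^+(\cV_{\mathcal K})$, which is a filtered colimit of complete rings.

\subsection{Construction of the atlas}

Every highest weight $\nu$ of $K$ extends to a character of $T$, and we use the same letter for an extension.

\begin{prop}\label{prop:atlas}
After replacing $\Gamma$ by a subgroup of finite index and enlarging $E$, there is a proper flat formal $\cO$-scheme $\fY$ with a period atlas such that
\[
h^i(Y,\cL_\nu)=h^i(X,W_\nu)
\]
for all $i$ and all $K$-dominant characters $\nu$ of $T$.
\end{prop}

\begin{proof}
\textit{Step 1. Descent to finite level.} The map $H\to H/P$ has sections Zariski locally over $\cO$. So we can cover $\mathcal S_\infty$ by finitely many affinoids $\cV_{a,\infty}$ as above, on which $\pi_{\mathrm{HT}}$ lifts to an element $\gamma_a\in H(\cO^+(\cV_{a,\infty}))$. By Theorem \ref{thm:CS}, $\gamma_a$ defines a section $\sigma_a$ of $\mathcal T$. On overlaps we have $\gamma_a^{-1}\gamma_b\in P(\cO^+)$, and its image in $M$ carries $\sigma_a$ to $\sigma_b$.

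By Elkik's theorem, at some common finite level $\mathcal K$ there are elements $g_a\in H(\cO^+(\cV_a))$ and sections $s_a$ of $\mathcal T$ over $\cV_a$ with the following property: they differ from $\gamma_a$ and $\sigma_a$ by integral elements congruent to $1$ modulo $p^2$. Here and below, integrality and congruences can be checked on $\mathcal S_\infty$, because it surjects onto $\mathcal S_{\mathcal K}$.

Write $s_b=s_am_{ab}$. Then $m_{ab}\in M(\cO^+(\cV_a\cap\cV_b))$, and
\begin{equation}\label{eq:cong}
g_a^{-1}g_b\bmod p^2\ \text{ lies in }P(\cO^+/p^2)\text{ and has image }m_{ab}\text{ in }M(\cO^+/p^2).
\end{equation}
After shrinking $\Gamma$, the variety $X$ is finite \'etale over the Shimura variety of level $\mathcal K$. After enlarging $E$, this cover is defined over $E$. We pull all the data back to $X$.

\textit{Step 2. A formal model.} Start with a flat projective model of $X$ over $\cO$. After an admissible blow-up and normalization, we obtain a normal proper formal model $\fX$ in which each member of the cover is the generic fibre of an open subscheme. Refine this to a finite affine cover. For an affine open $\Spf R$ of $\fX$, the ring $\cO^+$ of its generic fibre is $R$, by normality. So $g_a$ and $m_{ab}$ are defined on $\fX$, and \eqref{eq:cong} holds there.

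The cocycle $m_{ab}$ defines an $M$-torsor $\mathfrak T$ on $\fX$ with generic fibre $\mathcal T$. Since $N_P$ is an affine space, \eqref{eq:cong} lets us choose integral sections $p_{ab}$ of $P$ with image $m_{ab}$ and $g_ap_{ab}g_b^{-1}\equiv1\bmod p^2$.

\textit{Step 3. The flag bundle.} Let $\fY=\mathfrak T/B_M$. Cover $\fY$ by finitely many affine opens, each lying over a chart $a$ of $\fX$, on which the $B_M$-torsor $\mathfrak T\to\fY$ has a section $s_ac$ with $c$ an integral point of $M$. To this open we attach $g_ac\in H$. On the overlap of the opens given by $(a,c)$ and $(a',c')$, the element $c^{-1}p_{aa'}c'$ lies in $B$. Indeed, its image in $M$ is the transition function $c^{-1}m_{aa'}c'$ of the $B_M$-torsor. In particular, the images in $T$ form a cocycle. Moreover,
\[
(g_ac)(c^{-1}p_{aa'}c')(g_{a'}c')^{-1}=g_ap_{aa'}g_{a'}^{-1}\equiv1\bmod p^2 .
\]
So we have a period atlas.

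The map $Y\to X^{\mathrm{an}}$ is a locally trivial fibration with fibre $M/B_M$. By the Borel--Weil theorem, the derived direct image of $\cL_\nu$ is the bundle attached to $\mathcal T$ and the irreducible representation of $M$ of highest weight $\nu$. Over $\C$, this bundle is $W_\nu$. The equality of dimensions follows from GAGA.
\end{proof}

\section{The archimedean estimate}\label{sec:arch}

In this section, we prove a qualitative bound by the trace formula. The main point is uniformity near the walls of the Weyl chambers.

\subsection{The spectral measure}

All norms come from the Killing form. Write $\fg=\fk\oplus\fp$, and let $\Omega$ be the Casimir element of $\fg$. Fix $i$, and put $F=\tau_\nu\otimes\bigwedge^i\fp^+$. The space of $W_\nu$-valued $(0,i)$-forms is $(C^\infty(\Gamma\backslash G)\otimes F)^K$. By \cite{OO} (see also \cite{Par}), the suitably normalized Dolbeault Laplacian acts on it as
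\[
\Box=|\Lambda|^2-|\rho|^2-\Omega .
\]
For an irreducible unitary representation $\pi$, put $n(\pi)=\dim(\pi\otimes F)^K$. If $n(\pi)>0$, define $s(\pi)\ge0$ by
\[
s(\pi)^2=|\Lambda|^2-|\rho|^2-\pi(\Omega).
\]
Let $d\pi$ be the Plancherel measure, and let $\mu$ be the image of $n(\pi)\,d\pi$ under $s$.

The atom $\mu(\{0\})$ is the $G$-dimension of the $L^2$ Dolbeault cohomology of $G/K$ in degree $i$. By \cite{Sm,AS}, it equals $d(\Lambda)$ if $i=q(\Lambda)$ and vanishes otherwise. For regular $\Lambda$, the $L^2$ index theorem (see \cite{AS}) then gives
\begin{equation}\label{eq:chi}
\chi(X,W_\nu)=(-1)^{q(\Lambda)}\vol(\Gamma\backslash G)\,d(\Lambda).
\end{equation}

Below, $A$ denotes a constant which depends only on $G$ and may grow from line to line.

\begin{lem}\label{lem:planch}
We have $\mu([0,t])\ll D(\Lambda)(1+t)^A$ for $t\ge0$, and $\mu((0,t])\ll D(\Lambda)\,t$ for $0<t\le1$. The implied constants depend only on $G$.
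\end{lem}

\begin{proof}
We recall Harish-Chandra's Plancherel theorem \cite{HC}. The measure $d\pi$ is carried by the representations $\pi_{\delta,\sigma}$ induced from finitely many cuspidal parabolic subgroups. For each of them, write the Levi factor as $L\exp\fa$, with $\fa$ the split component. Then $\delta$ is a discrete series of $L$, and $\sigma\in\fa^*$. We may assume that $L$ has a compact Cartan subalgebra $\fb\subset\ft$. We regard $\sqrt{-1}\,\fb^*$ as a subspace of $\sqrt{-1}\,\ft^*$.

The restriction of $\delta$ to the identity component $L^0$ is a sum of boundedly many discrete series. Each discrete series of $L^0$ occurs for boundedly many $\delta$. Let $\vartheta$ be the Harish-Chandra parameter of any constituent. Then
\[
s(\pi_{\delta,\sigma})^2=|\Lambda|^2-|\vartheta|^2+|\sigma|^2 .
\]
By Harish-Chandra's product formula, the density of $d\pi$ with respect to $d\sigma$ is
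\begin{equation}\label{eq:density}
\ll\prod_\alpha\bigl(1+|\langle\vartheta+\sqrt{-1}\,\sigma,\alpha\rangle|\bigr),
\end{equation}
where $\alpha$ runs over the positive roots of $\fb\oplus\fa$.

We now bound $n(\pi_{\delta,\sigma})$. Write $S(V)$ for the spin module of an orthogonal representation $V$. Up to bounded multiplicity, $S$ takes direct sums to tensor products. We have $\tau_\nu\otimes\bigwedge^\bullet\fp^+=\tau'\otimes S(\fp)$, where $\tau'$ is the irreducible $\fk$-module with infinitesimal character $\Lambda$. Let $\fk_L\oplus\fp_L$ be the Cartan decomposition for $L$. There is an orthogonal $\fk_L$-module $\fr$, isomorphic to the nilradical of the parabolic subalgebra, such that
\[
\fk\cong\fk_L\oplus\fr,\qquad\fp\cong\fp_L\oplus\fa\oplus\fr .
\]
By Frobenius reciprocity,
\begin{equation}\label{eq:n}
n(\pi_{\delta,\sigma})\ll\sum_\varrho\,[\delta\otimes S(\fp_L):\varrho]\,[\tau'\otimes S(\fr):\varrho^\vee].
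\end{equation}
Here $\varrho$ runs over the irreducible $\fk_L$-modules. Let $\kappa$ be the highest weight of $\varrho$ plus the half sum $\rho'_c$ of the positive roots of $\fk_L$. We examine the two factors separately.

\textit{The first factor.} Consider one constituent of $\delta|_{L^0}$, with $\fk_L$-dominant parameter $\vartheta$. Let $\Psi$ be the set of roots of $L$ which are positive on $\vartheta$, and let $\rho'_n$ be the half sum of its non-compact roots. By Blattner's formula \cite{HS}, the $\fk_L$-type of highest weight $\zeta$ has multiplicity
\[
\sum_w\operatorname{sgn}(w)\,\mathcal Q\bigl(w(\zeta+\rho_c')-\vartheta-\rho_n'\bigr).
\]
Here $w$ runs over the Weyl group of $\fk_L$, and $\mathcal Q$ is the partition function of the non-compact roots in $\Psi$. Put $\beta_0=\zeta+\rho_c'-\vartheta-\rho_n'$. Each argument of $\mathcal Q$ is $\beta_0$ minus a sum of roots in $\Psi$. So the multiplicity vanishes unless $\beta_0$ is a sum of roots in $\Psi$, and it is $\ll(1+|\beta_0|)^A$.

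The weights of $S(\fp_L)$ are $-\rho'_n$ plus sums of roots in $\Psi$. Hence this constituent contributes to the first factor only if $\kappa=\vartheta+\beta_1$, with $\beta_1$ a sum of roots in $\Psi$. Its contribution is $\ll(1+|\beta_1|)^A$. Since $\langle\vartheta,\beta_1\rangle\ge0$, we have
\[
|\kappa|^2\ge|\vartheta|^2+|\beta_1|^2 .
\]

\textit{The second factor.} The weight $-\kappa$ occurs in $\varrho^\vee\otimes S(\fk_L/\fb)$. As $\fb$-modules, $\fr\oplus\fk_L/\fb\cong\fk/\ft\oplus\ft/\fb$. So, up to a constant, the second factor is at most the sum of the multiplicities in $\tau'\otimes S(\fk/\ft)$ of the $\ft$-weights $\eta$ with $\eta|_\fb=-\kappa$.

The character of $\tau'\otimes S(\fk/\ft)$ is invariant under the Weyl group $W_K$ of $K$ and has highest weight $\Lambda$. Thus the dominant conjugate of such an $\eta$ is $\Lambda-\beta_2$, with $\beta_2$ a sum of positive compact roots. The multiplicity of $\eta$ is $\ll(1+|\beta_2|)^A$, by comparison with a Verma module. By dominance and orthogonality,
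\[
|\Lambda|^2\ge|\eta|^2+|\beta_2|^2,\qquad|\eta|^2=|\kappa|^2+|\eta+\kappa|^2 .
\]

\textit{Conclusion.} For every non-zero term we have found
\[
s(\pi_{\delta,\sigma})^2\ge|\beta_1|^2+|\eta+\kappa|^2+|\beta_2|^2+|\sigma|^2 .
\]
Suppose that $s(\pi_{\delta,\sigma})\le t$. Then $|\sigma|\le t$, and $\eta$, $-\kappa$, $-\vartheta$ all lie within $3t$ of $W_K\Lambda$. They range over fixed lattices, so the sum of all the relevant terms of \eqref{eq:n}, over all $\delta$, is $\ll(1+t)^A$. A Cayley transform which is the identity on $\fb$ matches the roots of $\fb\oplus\fa$ with those of $\ft$. Hence \eqref{eq:density} is $\ll D(\Lambda)(1+t)^A$.

The given parabolic subgroup therefore contributes $\ll D(\Lambda)(1+t)^A\,t^{\dim\fa}$ to $\mu([0,t])$. This proves the first bound, and also the second when $\fa\ne0$. When $\fa=0$, the numbers $s^2=|\Lambda|^2-|\vartheta|^2$ are rational with bounded denominator. They then contribute nothing to $\mu((0,t])$ for $t$ smaller than a constant depending on $G$.
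\end{proof}

\subsection{Matrix coefficients}

Let $\xi\in\fg^*$ vanish on the orthogonal complement of $\ft$ and satisfy $\sqrt{-1}\,\xi=-\Lambda$ on $\ft$. For $|\Lambda|\ge1$, put $u=\xi/|\Lambda|$. Define
\[
Q_\pi=\int_K\tr F(k)\,\pi(k)\,dk ,
\]
where $dk$ is the probability Haar measure. The next proof uses localized vectors, as in the orbit method of Nelson--Venkatesh \cite{NV}.

\begin{lem}\label{lem:coeff}
Suppose that $|\Lambda|\ge1$ and $n(\pi)>0$. For $g$ in a fixed compact subset of $G$,
\[
|\tr(\pi(g)Q_\pi)|\ll n(\pi)\,(1+s(\pi))\int_K\min\Bigl(1,\frac{|\Lambda|^{-1/2}}{|k^{-1}gk\cdot u-u|}\Bigr)dk .
\]
\end{lem}

\begin{proof}
By Schur orthogonality, $\tr(\pi(g)Q_\pi)$ is a sum of $n(\pi)$ terms $\int_K\langle\pi(k^{-1}gk)v,v\rangle\,dk$. In each term, $v$ is a unit lowest weight vector in a $K$-type $\tau$ of $\pi$ which occurs in $F^\vee$. Its weight is $\eta=-\Lambda+O(1)$.

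Let $(X_j)$ be an orthonormal basis of $\fg$ adapted to $\ft\subset\fk\subset\fk\oplus\fp$, and let $\Omega_K$ be the Casimir element of $\fk$. Then
\[
\sum_j\|\pi(X_j)v\|^2=2\tau(\Omega_K)-\pi(\Omega)=|\eta|^2+O(|\Lambda|)+s(\pi)^2 .
\]
The terms with $X_j\in\ft$ contribute exactly $|\eta|^2$. Therefore
\[
\|\pi(X)v-\sqrt{-1}\,\xi(X)v\|\ll(|\Lambda|^{1/2}+s(\pi))\,|X|\qquad(X\in\fg).
\]
Insert this estimate on both sides of the identity
\[
\langle\pi(g)\pi(\Ad(g^{-1})X)v,v\rangle=-\langle\pi(g)v,\pi(X)v\rangle .
\]
We get $|\langle\pi(g)v,v\rangle|\cdot|g\cdot\xi-\xi|\ll|\Lambda|^{1/2}+s(\pi)$. Also $|\langle\pi(g)v,v\rangle|\le1$. Apply both bounds to $k^{-1}gk$.
\end{proof}

\subsection{The trace formula}

\begin{prop}\label{prop:little-o}
As $|\Lambda|\to\infty$ subject to $i\ne q(\Lambda)$, we have $h^i(X,W_\nu)=o(D(\Lambda))$.
\end{prop}

\begin{proof}
It suffices to treat sequences along which $u$ converges to a unit vector $u_0$. Choose an even Schwartz function $\varphi\ge0$ on $\R$, with $\varphi(0)=1$ and compactly supported Fourier transform. Let $0<\epsilon\le1$.

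By finite propagation speed \cite{CGT}, the operator $\varphi(\sqrt\Box/\epsilon)$ on $G/K$ has a smooth kernel supported within a distance $O(1/\epsilon)$ of the diagonal, uniformly in $\nu$. Its periodization is the kernel of the same operator on $X$. Let $f\in C_c^\infty(G)$ be the fibrewise trace of this kernel. Then
\begin{equation}\label{eq:trace}
h^i(X,W_\nu)\le\tr\varphi(\sqrt\Box/\epsilon)=\int_{\Gamma\backslash G}\sum_{\gamma\in\Gamma}f(x^{-1}\gamma x)\,dx .
\end{equation}
For almost all $\pi$ we have $\pi(f)=\varphi(s(\pi)/\epsilon)Q_\pi$, so Plancherel inversion gives
\[
f(g)=\int\varphi(s(\pi)/\epsilon)\,\tr(\pi(g^{-1})Q_\pi)\,d\pi .
\]

Since $i\ne q(\Lambda)$, the measure $\mu$ has no atom at $0$. By Lemma \ref{lem:planch} and the rapid decay of $\varphi$,
\[
f(1)=\int\varphi(s/\epsilon)\,d\mu(s)\ll\epsilon D(\Lambda),
\]
with a constant independent of $\epsilon$.

Now fix $\epsilon$ and a relatively compact fundamental domain. Only finitely many $\gamma$ contribute to \eqref{eq:trace}, and they lie in a set independent of $\nu$. By Lemmas \ref{lem:planch} and \ref{lem:coeff},
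\[
\frac{|f(x^{-1}\gamma x)|}{D(\Lambda)}\ll_\epsilon\int_K\min\Bigl(1,\frac{|\Lambda|^{-1/2}}{|(xk)^{-1}\gamma^{-1}(xk)\cdot u-u|}\Bigr)dk .
\]

Let $\gamma\ne1$. We claim that the real analytic set of $x\in G$ such that $\gamma$ fixes $x\cdot u_0$ is proper, and hence of measure zero. Otherwise $\gamma$ fixes pointwise the span of $G\cdot u_0$, which is a non-zero ideal of $\fg\cong\fg^*$. Then $\gamma$ has trivial image in a simple factor of $\bG^{\mathrm{ad}}_\R$. As $\gamma$ is rational and $\bG^{\mathrm{ad}}$ is $\Q$-simple, $\gamma$ is central in $\bG^{\mathrm{der}}$. It thus has finite order, which is impossible.

By dominated convergence, each $\gamma\ne1$ contributes $o(D(\Lambda))$ to \eqref{eq:trace}. Hence $\limsup h^i(X,W_\nu)/D(\Lambda)\ll_\Gamma\epsilon$. Let $\epsilon\to0$.
\end{proof}

\section{Bounds for cohomology and multiplicities}\label{sec:proof}

In this section, we deduce the results stated in the introduction.

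\subsection{Coherent cohomology}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:chi}, it is enough to treat the degrees $i\ne q(\Lambda)$. Pullback to a finite \'etale cover is injective on coherent cohomology. So we may shrink $\Gamma$ and assume the conclusion of Proposition \ref{prop:atlas}.

Suppose that the bound fails. Then there are a degree $i$ and a sequence of weights $\nu$, with $i\neq q(\Lambda)$, along which
\begin{equation}\label{eq:bad}
h^i(X,W_\nu)\,g_b(\Lambda)/D(\Lambda)\longrightarrow\infty .
\end{equation}
The ratio $h^i(X,W_\nu)/D(\Lambda)$ is bounded by Proposition \ref{prop:little-o}. Hence $g_b(\Lambda)\to\infty$.

Use the positive system of Section \ref{sec:alg}, for the Borel subgroup $B$ of Section \ref{sec:HT}. After passing to a subsequence, we may assume the following.
\begin{itemize}
\item There is a fixed $w$ such that $w^{-1}\Lambda$ is dominant.
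\item The set $I$ of simple roots $\alpha$ with $\langle w^{-1}\Lambda,\alpha^\vee\rangle>b$ is fixed. It is non-empty, since $g_b(\Lambda)\to\infty$.
\item The coordinates $\langle w^{-1}\Lambda,\alpha^\vee\rangle$ are constant for $\alpha\notin I$, and constant modulo $\langle\omega_\alpha,\alpha^\vee\rangle$ for $\alpha\in I$.
\end{itemize}
The coordinates for $\alpha\in I$ are at least $g_b(\Lambda)$. After discarding finitely many terms, we can therefore write $\nu=w\lambda+\nu_0$, with $\nu_0$ fixed, $\lambda\in\mathcal P_I$ and $m(\lambda)\gg g_b(\Lambda)$. We extend $\nu_0$ to $T$ once and for all. By \eqref{eq:weyl}, we have $D(\Lambda)\asymp\dim V_\lambda$.

Theorem \ref{thm:rigid} and Proposition \ref{prop:atlas} now give a subsequence and an integer $r$ with
\[
h^i(X,W_\nu)=r\dim V_\lambda+O\bigl(D(\Lambda)/g_b(\Lambda)\bigr).
\]
By Proposition \ref{prop:little-o}, the left side is $o(\dim V_\lambda)$. So $r=0$, and this contradicts \eqref{eq:bad}.
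\end{proof}

\subsection{Limits of discrete series}

\begin{proof}[Proof of Corollary \ref{cor:limits}]
We recall why these representations occur in coherent cohomology (see also \cite{Ha}). Take the parameter $\Lambda$ of $\pi$ to be $K$-dominant, and let $\Psi$ be the positive system defining $\pi$. By non-degeneracy, $\nu=\Lambda-\rho$ is a highest weight of $K$. Let $\rho_c$ be the half sum of the positive compact roots, and $\rho_n^\Psi$ the half sum of the non-compact roots in $\Psi$.

The lowest $K$-type of $\pi$ has highest weight $(\Lambda-\rho_c)+\rho_n^\Psi$. Now $\Lambda-\rho_c$ is the highest weight of the module $\tau'$ in the proof of Lemma \ref{lem:planch}, and $\rho_n^\Psi$ is the highest weight of a summand of $S(\fp)$. So this $K$-type occurs in $\tau'\otimes S(\fp)=\tau_\nu\otimes\bigwedge^\bullet\fp^+$. Thus $n(\pi^\vee)>0$ in some degree $i$, and $s(\pi^\vee)=0$. By Hodge theory and complex conjugation,
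\[
m(\pi,\Gamma)=m(\pi^\vee,\Gamma)\le h^i(X,W_\nu).
\]
Since $\Lambda$ is singular, Theorem \ref{thm:main} gives the first assertion.

For the second, take $b=\max_\alpha|\langle\Lambda_0,\alpha^\vee\rangle|$. For large $j$, we then have $D(\Lambda_0+j\Lambda_1)\asymp j^N$ and $g_b(\Lambda_0+j\Lambda_1)\asymp j$.
\end{proof}

\begin{thebibliography}{CGT}
\footnotesize

\bibitem[AS]{AS} M. Atiyah and W. Schmid, \emph{A geometric construction of the discrete series for semisimple Lie groups}, Invent. Math. 42 (1977).

\bibitem[AW]{AW} K. Ardakov and S. Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).

\bibitem[CE]{CE} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

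\bibitem[CS]{CS} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).

\bibitem[CuS]{CuS} S. D. Cutkosky and V. Srinivas, \emph{On a problem of Zariski on dimensions of linear systems}, Ann. of Math. 137 (1993).

\bibitem[DD]{DD} J. Denef and L. van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. 128 (1988).

\bibitem[Du]{Du} W. Duke, \emph{The dimension of the space of cusp forms of weight one}, Internat. Math. Res. Notices (1995), no. 2.

\bibitem[DW]{DW} D. DeGeorge and N. Wallach, \emph{Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$}, Ann. of Math. 107 (1978).

\bibitem[FGT]{FGT} T. Finis, F. Grunewald and P. Tirao, \emph{The cohomology of lattices in $\mathrm{SL}(2,\C)$}, Experiment. Math. 19 (2010).

\bibitem[Fu]{Fu} W. Fu, \emph{Sharp bounds for multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024).

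\bibitem[GR]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[GS]{GS} L. Guerrero S\'anchez and H. Souza, \emph{Asymptotics of rational representations for algebraic groups}, arXiv:2405.17360.

\bibitem[Ha]{Ha} M. Harris, \emph{Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes}, J. Differential Geom. 32 (1990).

\bibitem[HC]{HC} Harish-Chandra, \emph{Harmonic analysis on real reductive groups III. The Maass--Selberg relations and the Plancherel formula}, Ann. of Math. 104 (1976).

\bibitem[HS]{HS} H. Hecht and W. Schmid, \emph{A proof of Blattner's conjecture}, Invent. Math. 31 (1975).

\bibitem[Hu]{Hu} Y. Hu, \emph{Multiplicities of cohomological automorphic forms on $\mathrm{GL}_2$ and mod $p$ representations of $\mathrm{GL}_2(\Q_p)$}, J. Eur. Math. Soc. 23 (2021).

\bibitem[Ko]{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961).

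\bibitem[Ma1]{Ma1} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\mathrm{GL}_2$}, Ann. of Math. 175 (2012).

\bibitem[Ma2]{Ma2} S. Marshall, \emph{Bounds for the number of cohomological automorphic representations of $\mathrm{GL}_3/\Q$ in the weight aspect}, arXiv:1812.03134.

\bibitem[NV]{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

\bibitem[OO]{OO} K. Okamoto and H. Ozeki, \emph{On square-integrable $\bar\partial$-cohomology spaces attached to hermitian symmetric spaces}, Osaka J. Math. 4 (1967).

\bibitem[Pan]{Pan} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem[Par]{Par} R. Parthasarathy, \emph{Dirac operator and the discrete series}, Ann. of Math. 96 (1972).

\bibitem[PS]{PS} V. Pilloni and B. Stroh, \emph{Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec 40 (2016).

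\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[Sc]{Sc} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[Sm]{Sm} W. Schmid, \emph{$L^2$-cohomology and the discrete series}, Ann. of Math. 103 (1976).

\end{thebibliography}

\end{document}
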